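\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}

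\title[K-semistable Fano varieties of arbitrary volume]
{Anticanonical systems on K-semistable Fano varieties of arbitrary volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a K-semistable Fano variety of dimension $n$, with no lower bound on its volume. Let $m$ run over the multiples of a number depending only on $n$, and let $m_j$ be the first $m$ for which the image of $|-mK_X|$ has dimension at least $j$. We prove that $h^0(-mK_X)$ equals $\prod_j\max\{1,m/m_j\}$ for every $m$, up to a factor depending only on $n$. In particular, the anticanonical Hilbert function is uniformly doubling and $m_1\cdots m_n(-K_X)^n$ is bounded. We prove the same for the Hilbert function of the normalized volume minimizer of a klt singularity of bounded Cartier index.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, the ground field is $\C$.

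K-semistable Fano varieties of fixed dimension form a bounded family once their volumes are bounded away from zero \cite{Ji20}. The same is true of K-semistable Fano cones \cite{XZ24}. Uniform statements about anticanonical systems follow at once in this range. Their analytic predecessor, the partial $C^0$-estimate of Donaldson and Sun \cite{DS14}, rests on a similar non-collapsing hypothesis.

The volume of a singular K-semistable Fano variety can, however, be arbitrarily small. The systems $|-mK_X|$ then remain non-birational for an arbitrarily long time, and asymptotic Riemann--Roch does not describe them. Birkar's theorem on complements \cite{Bi19} supplies one section in bounded degree. This paper treats the whole range between that section and the asymptotic regime.

\begin{prob}\label{prob}
Describe the systems $|-mK_X|$ on a K-semistable Fano variety $X$, with constants independent of $m$ and of the volume. In particular, is $h^0(-2mK_X)/h^0(-mK_X)$ bounded in terms of the dimension, for all $m$ divisible by a fixed number? Does the local analogue hold for klt singularities?
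\end{prob}

\begin{rem}
(1) Problem \ref{prob} asks what remains of the boundedness theorems above when the volume collapses. We do not know a place where it is recorded as a formal conjecture.

(2) For $\epsilon$-lc Fano varieties the answer is given by effective birationality and boundedness \cite{Bi19,Bi21}, with constants depending on $\epsilon$.

(3) For toric varieties one has to count lattice points in the multiples of a polytope with barycentre at the origin. This is done by Minkowski's second theorem and its discrete version \cite{BHW93}.

(4) Ambro and Ito \cite{AI20} proved an analogue of Minkowski's second theorem for arbitrary line bundles. Their successive minima are asymptotic invariants, of the same kind as Seshadri constants. The minima used here are the degrees in which sections actually appear.

(5) Locally, the existence of a single function with log canonical threshold bounded from below is the Birkar--Shokurov conjecture. A proof for $\epsilon$-lc germs is given in \cite{OAI26}; we do not use it. For germs of bounded index, Theorem \ref{thm:local} controls all $n$ minima.
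\end{rem}

\medskip
\noindent\textbf{Fano varieties.}
Our main result answers Problem \ref{prob}. It needs only a lower bound for the $\alpha$-invariant
$$\alpha(X,\Delta)=\inf\{\lct(X,\Delta;G)\mid 0\le G\sim_\Q-(K_X+\Delta)\}.$$
A K-semistable pair of dimension $n$ has $\alpha\ge 1/(n+1)$ \cite{FO18,BJ20}. For a finite set $\mathfrak R\subset[0,1]\cap\Q$, put $\Phi(\mathfrak R)=\{1-r/l\mid r\in\mathfrak R,\ l\in\Z_{>0}\}$.

\begin{thm}\label{thm:main}
Fix $n\in\Z_{>0}$, $\alpha>0$ and a finite set $\mathfrak R\subset[0,1]\cap\Q$. There are positive integers $N$ and $C$ with the following property. Let $(X,\Delta)$ be a projective klt pair of dimension $n$ such that
\begin{itemize}
\item the coefficients of $\Delta$ lie in $\Phi(\mathfrak R)$,
\item $A=-(K_X+\Delta)$ is nef and big, and
\item $\alpha(X,\Delta)\ge\alpha$.
\end{itemize}
For $m\in N\Z_{>0}$ let $\phi_m$ be the map defined by $|\lfloor mA\rfloor|$. For $1\le j\le n$ let $m_j$ be the least such $m$ with $\dim\phi_m(X)\ge j$. Then, for every $m\in N\Z_{>0}$:
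\begin{enumerate}
\item $\displaystyle \frac1C\prod_{j=1}^n\max\Big\{1,\frac m{m_j}\Big\}\le h^0(\lfloor mA\rfloor)\le C\prod_{j=1}^n\max\Big\{1,\frac m{m_j}\Big\}$;
\item $1\le m_1\cdots m_n\,A^n\le C$;
\item the function field of $\phi_{Cm}(X)$ contains the algebraic closure in $\C(X)$ of the function field of $\phi_m(X)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:doubling}
For every $n$ there are $N$ and $C$ such that
$$h^0(-2mK_X)\le C\,h^0(-mK_X)$$
for every K-semistable Fano variety $X$ of dimension $n$ and every $m\in N\Z_{>0}$.
\end{cor}

The numbers $m_j$ can have unrelated orders of magnitude. For the product of the K-semistable pairs $(\PP^1,(1-1/q_j)(0+\infty))$, with $q_1\le\dots\le q_n$, they are comparable to the $q_j$. The bound on $\alpha$ cannot be dropped.

\begin{exa}
Let $X=\PP(1,1,r)$ have rays $(1,0)$, $(-1,r)$, $(0,-1)$. Let $\Delta$ be $1-1/q$ times the divisor of the last ray, where $r\ge2q$. The polytope of $A$ is
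$$\{x\ge-1,\ -x+ry\ge-1,\ y\le1/q\}.$$
Hence $h^0(\lfloor mA\rfloor)=2m+1$ for $m<q$, whereas $h^0(qA)>r$.
\end{exa}

\medskip
\noindent\textbf{Klt singularities.}
Let $x\in X$ be a klt singularity of dimension $n$. Let $v$ be the valuation minimizing the normalized volume, scaled to have log discrepancy $1$. For $t\ge0$ put
$$H(t)=\dim_\C\mathcal O_{X,x}/\{g\mid v(g)>t\}.$$
Let $\mu_j$ be the least $t$ such that $\gr_v\mathcal O_{X,x}$ contains $j$ algebraically independent homogeneous elements of degree at most $t$.

\begin{thm}\label{thm:local}
For $n,I\in\Z_{>0}$ there is a constant $C$ with the following property. If $x\in X$ is klt of dimension $n$ and $IK_X$ is Cartier, then for all $t\ge0$
$$\frac1C\prod_{j=1}^n\max\Big\{1,\frac t{\mu_j}\Big\}\le H(t)\le C\prod_{j=1}^n\max\Big\{1,\frac t{\mu_j}\Big\}.$$
Moreover $H(2t)\le CH(t)$ and $1/C\le\mu_1\cdots\mu_n\,\widehat{\vol}(x,X)\le C$.
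\end{thm}

The index is needed here: for the quotient singularity $\frac1r(1,1)$, the function $H$ jumps from $1$ to $r+2$.

\medskip
\noindent\textbf{Balanced divisors.}
Both theorems come from one statement on log Calabi--Yau pairs. For an effective $\Q$-divisor $P$ on a normal projective variety $X$ of dimension $n$ and a real number $m>0$, put
$$V_m=\{g\in\C(X)^*\mid \dv g+mP\ge0\}\cup\{0\}.$$
Let $\C(V_m)$ be the field generated by $V_m$. Let $\lambda_j\in(0,\infty]$ be the least $m$ for which this field has transcendence degree at least $j$, and put
$$\Pi(m)=\prod_{j=1}^n\max\{1,m/\lambda_j\}.$$

\begin{thm}\label{thm:balanced}
For $n,N\in\Z_{>0}$ and $c\ge1$ there is a constant $C$ with the following property. Let $(X,B)$ be a projective lc pair of dimension $n$, with $X$ of Fano type and $N(K_X+B)\sim0$. Let $P$ be an effective, nef and big $\Q$-Cartier $\Q$-divisor such that
\begin{itemize}
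\item $\Supp P\subset\Supp B$, and the components of $P$ outside $\lfloor B\rfloor$ have coefficient at least $1/c$,
\item every effective $G\sim_\Q P$ has multiplicity at most $c$ at a very general point, and
\item $v(G)\le c\,v(P)$ for every such $G$ and every lc place $v$ of $(X,B)$.
\end{itemize}
Then for every $m>0$ we have
$$n^{-n}\Pi(m)\le\dim V_m\le C\,\Pi(m),$$
and $\C(V_{Cm})$ contains the algebraic closure of $\C(V_m)$ in $\C(X)$. Moreover
$$1\le\lambda_1\cdots\lambda_n\,P^n\le C.$$
\end{thm}

Nothing is assumed about the size of the coefficients of $P$ along $\lfloor B\rfloor$. For a toric pair, the last hypothesis says that the polytope of $P$ is symmetric about the origin up to a bounded factor.

The proof is by induction on the dimension. The lc place with the least value of $v(P)$ produces a Mori fibre space whose fibres have very small $P$-degree, so that all sections of low degree come from the base. We then have to show that the base inherits the last hypothesis and accounts for the whole volume. The tools for this are Birkar's boundedness theorems and the ACC for log canonical thresholds.

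\section{Preliminaries}

We use the language of \cite{KM98,BCHM,BZ16}. A prime divisor over $X$ is identified with its $\Z$-valued valuation $v$. An lc place is always a prime divisor over $X$.

\subsection{b-divisors}
For a b-divisor $\bD$ we write $\bD(v)$ for its coefficient at $v$, and $D_Y$ for its trace on a model $Y$. The pullbacks of a $\Q$-Cartier divisor $P$ form the b-divisor $\overline P$. If $\bL$ is b-nef, then $\bL^n$ is its top self-intersection on a model where it descends. By the negativity lemma, $\bL\le\overline{L_Y}$ for every $\Q$-factorial projective model $Y$.

\subsection{The canonical bundle formula}\label{ss:cbf}
Let $f:X\to Z$ be a contraction of projective varieties. A prime divisor $v$ over $X$ \emph{lies over} a prime divisor $w$ over $Z$ if $v|_{\C(Z)}=e_vw$ with $e_v>0$.

Let $(X,B+\bM)$ be a generalized sub-pair with rational coefficients and log discrepancies $a(v)$. Assume that $K_X+B+M_X\sim_\Q f^*Q$, and that over the generic point of $Z$ it is an lc generalized pair. Put
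$$a'(w)=\min\{a(v)/e_v\mid v\text{ lies over }w\}.$$
The discriminant $\bB'$ is defined by $\bB'(w)=1-a'(w)$. The moduli part $\overline Q-\bK-\bB'$ is $\Q$-Cartier and b-nef \cite[Theorem 1.4]{Fi20}. Taking the discriminant commutes with restriction to a general hyperplane section of the base, as one sees on a log resolution.

\subsection{Fano type varieties}\label{ss:ft}
On a $\Q$-factorial variety of Fano type one can run the MMP of any divisor \cite{BCHM}. The Fano type property passes to birational contractions and to bases of contractions. It also passes to the extraction of finitely many divisors with log discrepancy less than $1$ for an lc generalized Calabi--Yau pair. See \cite[Lemma 2.8]{PS09} and \cite[2.13]{Bi19}.

We will often use the following standard fact.

\begin{lem}\label{lem:big}
Let $W$ be smooth and projective, and let $\Xi$ be a simple normal crossing $\Q$-divisor with coefficients at most $1-\epsilon$, where $0<\epsilon\le1$. If $M$ is a nef and big $\Q$-divisor, then $(W,\Xi+H)$ is $\frac\epsilon2$-lc for some effective $H\sim_\Q M$.
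\end{lem}

\begin{proof}
Write $M\sim_\Q A_l+E/l$, with $A_l$ ample and $E\ge0$ independent of $l$. Take $l\gg0$ and $A_l$ general.
\end{proof}

\subsection{Boundedness theorems}
We collect the results on which the proof rests.

\begin{thm}\label{thm:known}
Fix an upper bound for the dimension and numbers $\epsilon>0$, $r,N\in\Z_{>0}$. The constants below depend only on these data.
\begin{enumerate}
\item \cite[Theorem 1.1]{Bi21} The $\epsilon$-lc Fano varieties form a bounded family.
\item \cite[Theorem 1.8]{Bi21} There is $t>0$ as follows. Let $(F,\Theta)$ be projective and $\epsilon$-lc, let $A$ be very ample with $A^{\dim F}\le r$, and let $G\ge0$ be $\Q$-Cartier. If $A-\Theta$ and $A-G$ are pseudo-effective, then $(F,\Theta+tG)$ is lc.
\item \cite[Theorem 1.1]{Bi23a} There is $m_0\in\Z_{>0}$ as follows. Let $Y$ be projective and $\epsilon$-lc. Let $R$ be effective, nef and big, with non-zero coefficients at least $\epsilon$ and with $R-K_Y$ pseudo-effective. Then $|\lfloor m_0R\rfloor|$ defines a birational map.
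\item \cite[Theorem 1.1]{Bi23b} There is $\delta>0$ as follows. Let $(Y,\Delta)$ be $\epsilon$-lc and let $Y\to U$ be a contraction with $K_Y+\Delta\sim_\Q0/U$ and $-K_Y$ big over $U$. Then the coefficients of the discriminant are at most $1-\delta$.
\item \cite[Theorem 1.5]{BZ16} There is a rational $\eta_0\in(0,1)$ as follows. Let $(Y,B+\bM)$ be a $\Q$-factorial generalized pair with $NB$ integral and $N\bM$ b-Cartier. If $(Y,(1-\eta_0)(B+\bM))$ is lc, then so is $(Y,B+\bM)$.
\item \cite[Theorem 1.2]{FM20} There is $q\in\Z_{>0}$ as follows. Let $(Y,B+\bM)$ be an lc generalized pair with $NB$ integral and $N\bM$ b-Cartier. Let $Y\to U$ be a Fano type contraction with $-(K_Y+B+M_Y)$ nef over $U$. Then, over a neighbourhood of any point of $U$, there is $B^+\ge B$ with $(Y,B^++\bM)$ lc and $q(K_Y+B^++M_Y)\sim0$.
\end{enumerate}
\end{thm}

\section{Balanced systems}

The hypotheses of Theorem \ref{thm:balanced} do not pass directly to the base of a fibration. In this section we enlarge them. The divisor $P$ is no longer nef, and the inequalities on valuations are recorded by an auxiliary b-divisor $\bD$, which plays the role of $s\overline P$. From now on $N\ge2$ and $c\ge1$ are integers.

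\begin{defn}\label{defn:system}
An \emph{$(n,N,c)$-system} consists of
\begin{itemize}
\item a $\Q$-factorial projective variety $X$ of Fano type and dimension $n$,
\item an lc generalized pair $(X,B+\bM)$, with $K_X+B+M_X=0$ and $N\bM$ b-Cartier,
\item an effective $\Q$-divisor $P$, an effective $\Q$-Cartier b-divisor $\bD$, and a rational number $s>0$,
\end{itemize}
subject to the following conditions, where $g$ is any non-zero element of any $V_m$.
\begin{enumerate}
\item[(S1)] $\Supp P\subset\Supp B$, and the components of $P$ outside $\lfloor B\rfloor$ have coefficient at least $1/c$.
\item[(S2)] For a very general point $x$, all such $g$ satisfy $\ord_xg\le cm$.
\item[(S3)] $\bL:=\bM+\bD$ is b-nef and big, $D_X\le sP+B$, and $\bD(v)\ge1/c$ for every lc place $v$.
\item[(S4)] $v(g)\ge-\frac{cm}s\bD(v)$ for every $v$, and $v(g)\le\frac{cm}s\bD(v)$ for every lc place $v$.
\end{enumerate}
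A point is regarded as a system of dimension $0$, with $\bL^0=1$, $V_m=\C$ and $\Pi=1$.
\end{defn}

We write $a(v)$ for the log discrepancy of $(X,B+\bM)$, and put $\bB(v)=1-a(v)$. Then $\bK+\bB+\bM=0$, so $a(v)\in\frac1N\Z$. The symbol $a(v,Y)$ denotes the log discrepancy of a model $Y$ with zero boundary.

\begin{thm}\label{thm:system}
There is $C=C(n,N,c)$ such that every $(n,N,c)$-system satisfies:
\begin{enumerate}
\item[(a)] $\bL^n\le C\,\Pi(s)$;
\item[(b)] $\dim V_m\le C\,\Pi(m)$ for $m\le s/C$;
\item[(c)] $\C(V_{Cm})$ contains the algebraic closure of $\C(V_m)$ in $\C(X)$ for $m\le s/C$.
\end{enumerate}
\end{thm}

We prove this in Section \ref{sec:induction}. We first record how the data change with the model.

\begin{lem}\label{lem:model}
Given a system, let $X\dashrightarrow Y$ be a birational contraction onto a $\Q$-factorial projective variety, and let $P_Y$ be the pushforward of $P$.
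\begin{enumerate}
\item Every lc place $v$ satisfies
\begin{align}
a(v,Y)&=v(B_Y)+v(M_Y)-\bM(v),\label{eq:place}\\
\bD(v)&\le s\,v(P_Y)+a(v,Y).\label{eq:D}
\end{align}
\item The divisors $v$ with $a(v,Y)<1/N$ are finite in number and are lc places. Extracting them gives a $\Q$-factorial $\frac1N$-lc variety of Fano type.
\end{enumerate}
\end{lem}

\begin{proof}
For every $v$ we have
$$a(v)=a(v,Y)-v(B_Y)-\big(v(M_Y)-\bM(v)\big).$$
This gives \eqref{eq:place}. From $\bL\le\overline{L_Y}$ we get $\bD(v)\le v(D_Y)+v(M_Y)-\bM(v)$. Now \eqref{eq:D} follows from $D_Y\le sP_Y+B_Y$.

The same formula shows $a(v)\le a(v,Y)$, so $a(v,Y)<1/N$ forces $a(v)=0$. There are finitely many such $v$ because $Y$ is klt. On their extraction the crepant boundary of $Y$ is effective, so the extraction is $\frac1N$-lc. It is of Fano type by \S\ref{ss:ft}.
\end{proof}

\section{Descent along a Mori fibre space}

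The aim of this section is to prove the following inductive step.

\begin{prop}\label{prop:descent}
Let $\theta\in(0,\frac12]$ be rational. There are $N',c',C$, depending only on $n,N,c,\theta$, with the following property. Suppose that $K_X+2\theta sP$ is not pseudo-effective for an $(n,N,c)$-system. Then there is a $(k,N',c')$-system with $k<n$ and the same $s$, on a variety $Z$ whose function field is an algebraically closed subfield of $\C(X)$ in the relative sense. Its data, marked by primes, satisfy
\begin{enumerate}
\item $V'_m=V_m\cap\C(Z)$ for all $m$,
\item $V'_m=V_m$ for $m\le s/C$, and
\item $\bL^n\le C\,\bL'^{\,k}$.
\end{enumerate}
\end{prop}

\begin{proof}
All constants in this proof depend only on $n,N,c,\theta$.

\smallskip
\emph{Step 1. We reduce to the case where $X$ is $\frac1N$-lc and $\bL$ descends to $X$.}
Since $L_X$ is the pushforward of a nef divisor, an $L_X$-MMP contracts no divisor. Replace $X$ by its outcome, and replace $\bD$ by $\overline{L_X}-\bM$. This increases $\bD$ and does not change its trace on $X$. So the axioms persist, and $\bL^n$ does not decrease.

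Next extract the divisors with $a(v,X)<1/N$, and replace $P$ by its pullback. The spaces $V_m$ do not change. The new divisors lie in $\lfloor B\rfloor$, and the inequality $D_X\le sP+B$ holds along them by \eqref{eq:D}.

\smallskip
\emph{Step 2. We construct the fibration.}
We have $L_X\le M_X+B+sP=sP-K_X$. If $K_X+\theta L_X$ were pseudo-effective, then so would be $(1-\theta)K_X+\theta sP$, contrary to the hypothesis. The nef divisor $L_X$ is semi-ample, so a $(K_X+\theta L_X)$-MMP is the MMP of a $\frac1N$-lc pair. It ends with a Mori fibre space $f:X_1\to Z_1$. Put $k=\dim Z_1$ and $d=n-k$.

A general fibre $F$ is a $\frac1N$-lc Fano variety, and $-K_F-\theta L_{X_1}|_F$ is ample. By Theorem \ref{thm:known}(1) there are a constant $r\in\Z_{>0}$ and a very ample divisor $A$ on $F$ with $A^d\le r$ and $A+K_F$ ample. As $M_{X_1}|_F$ is pseudo-effective, we get $D_{X_1}|_F\cdot A^{d-1}\le r/\theta$. Hence
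\begin{equation}\label{eq:horizontal}
\bD(E)\le r/\theta\quad\text{for every horizontal prime divisor $E$ on $X_1$.}
\end{equation}
By (S4), an element of $V_m$ has no horizontal pole on $X_1$ if $m<\theta s/(cr)$. Thus
\begin{equation}\label{eq:low}
V_m\subset\C(Z_1)\quad\text{for }m<\theta s/(cr).
\end{equation}
If $k=0$, then $\bL^n\le r/\theta^n$ and the proof is complete. Assume $k>0$.

Put $\eta=\eta_0\theta/(Nr)$, with $\eta_0$ as in Theorem \ref{thm:known}(5). Consider the generalized sub-pair with boundary and nef part
$$\bB^\eta=\bB-\eta\bD,\qquad \bM^\eta=\bM+\eta\bD=(1-\eta)\bM+\eta\bL.$$
Its nef part is big. Its log discrepancies satisfy
$$a_\eta(v)=a(v)+\eta\bD(v)\ge\epsilon:=\min\{1/N,\eta/c\}.$$
We have $\Supp D_{X_1}\subset\Supp B_{X_1}$. So \eqref{eq:horizontal} gives, for the horizontal parts on $X_1$,
\begin{equation}\label{eq:close}
(B^\eta_{X_1})^h\ge(1-\eta_0)B_{X_1}^h\ge0.
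\end{equation}
Therefore \S\ref{ss:cbf} applies to both $(\bB,\bM)$ and $(\bB^\eta,\bM^\eta)$, with $Q=0$. Let $a'$ and $a'_\eta$ be the resulting functions on divisors over $Z_1$. Let $\bM'$ and $\bL'$ be the respective moduli parts, and let $\bB'$ be the discriminant of $(\bB,\bM)$. Put $\bD'=\bL'-\bM'$. Then
$$\bD'(w)=a'_\eta(w)-a'(w)\ge0.$$

\smallskip
\emph{Step 3. We construct models over a divisor of the base.}
Fix a prime divisor $w$ over $Z_1$, and a smooth projective model $Z'$ over $Z_1$ containing it. Let $W$ be a smooth projective model over $X_1$ that maps to $Z'$; we call this morphism $f$ too. We choose $W$ so that $\bM$ and $\bD$ descend to it, and so that $B_W$, $D_W$, $f^*w$ and the exceptional divisors over $X_1$ together have simple normal crossings. We work over a neighbourhood $U\subset Z'$ of the generic point of $w$, which we shrink freely. In particular, the vertical components that occur all dominate $w$.

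Suppose that $(W,\Delta)$ is klt over $U$, that $\Delta$ is big over $U$, and that $K_W+\Delta\sim_\Q G/U$, where
\begin{itemize}
\item $G\ge0$, and its horizontal components are exceptional over $X_1$, and
\item some component of $f^*w$ is not a component of $G$.
\end{itemize}
By \cite{BCHM}, a $(K_W+\Delta)$-MMP with scaling over $U$ ends with a $\Q$-factorial minimal model $Y$. We claim that it contracts exactly the components of $G$.

It is a $G$-MMP, so it contracts nothing else. The horizontal components are contracted by the negativity lemma on the generic fibre. What remains of $G$ is effective, vertical and nef over $U$, and it misses a component of the fibre over $w$. So it vanishes by Zariski's lemma. This proves the claim. It follows that $K_Y+\Delta_Y\sim_\Q0/U$ and that $Y$ is of Fano type over $U$.

\smallskip
\emph{Step 4. We show that $a'_\eta(w)\ge\delta$ for a constant $\delta>0$.}
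Let $t\ge0$ be the least number for which some component of $f^*w$ has non-negative coefficient in $\Xi=B^\eta_W+tf^*w$. Over $U$, all coefficients of $\Xi$ are at most $1-\epsilon$. Write $\Xi=\Xi^+-\Xi^-$ as a difference of effective divisors without common components. By Lemma \ref{lem:big} there is an effective $H\sim_\Q M^\eta_W$ such that $(W,\Xi^++H)$ is $\frac\epsilon2$-lc over $U$.

Apply Step 3 with $\Delta=\Xi^++H$ and $G=\Xi^-$. The resulting pair $(Y,\Delta_Y)$ is $\frac\epsilon2$-lc, and it is crepant to $(W,\Xi+H)$. So its lc threshold over $w$ is at most $a'_\eta(w)-t$. By Theorem \ref{thm:known}(4), this threshold is at least a constant $\delta>0$.

\smallskip
\emph{Step 5. We show that a divisor computing $a'_\eta(w)$ also computes $a'(w)$, and that $a'(w)$ has bounded denominator.}
Let $v$ be a component of $f^*w$ with $a_\eta(v)/e_v=a'_\eta(w)$. Take a rational $t$ slightly less than $a'_\eta(w)$, and put $\Xi=B^\eta_W+tf^*w$. Over $U$ its coefficients are less than $1$, and its coefficient along $v$ is positive.

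Let $E$ be the sum of the horizontal exceptional divisors over $X_1$ and of the components of $f^*w$ other than $v$. Put $G=\Xi^-+\epsilon'E$ with $\epsilon'>0$ small and rational. Put $\Delta=\Xi+G+H$, where $H\sim_\Q M^\eta_W$ is effective and chosen so that $(W,\Delta)$ is klt over $U$. Step 3 gives a $\Q$-factorial variety $Y$ of Fano type over $U$. It has the same horizontal divisors as $X_1$, and $v$ is its only divisor over $w$.

The generalized sub-pair obtained from $(\bB^\eta,\bM^\eta)$ by adding $a'_\eta(w)f^*w$ is lc over $U$. Its boundary on $Y$ is $(B^\eta_Y)^h+v$. By \eqref{eq:close} and $\eta\le\eta_0$, the generalized pair
$$\big(Y,(1-\eta_0)(B_Y^h+v+\bM)\big)$$
is lc. By Theorem \ref{thm:known}(5), $(Y,B_Y^h+v+\bM)$ is lc. Now
$$B_Y^h+v=B_Y+t_0f^*w,\qquad t_0=a(v)/e_v.$$
So $a'(w)\ge t_0$, and the reverse inequality holds by definition. We conclude that
\begin{equation}\label{eq:lift}
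a'(w)=a(v)/e_v,\qquad \bD'(w)=\eta\,\bD(v)/e_v.
\end{equation}

Apply Theorem \ref{thm:known}(6) to $(Y,B_Y^h+v+\bM)$ at a point of $w\cap U$. We obtain $B^+=B_Y^h+v+R$ with $R\ge0$ and $q(t_0f^*w+R)\sim0$ over a neighbourhood of that point. The divisor $R$ is numerically trivial on the generic fibre, hence vertical. It does not contain $v$, since the pair is lc. A rational function with vertical divisor comes from the base, so its order along $v$ is divisible by $e_v$. Hence $q\,a'(w)=qt_0\in\Z$. Put $N'=2q$.

\smallskip
\emph{Step 6. We show that $\bL^n\le C\,\bL'^{\,k}$.}
Choose $f:W\to Z'$ as above, with $\bL'$ descending to $Z'$. Write $L=L_W$ and $L'=L'_{Z'}$. Let $F_W$ be a general fibre of $W\to Z'$; it maps birationally onto $F$.

We first find a constant $\gamma\in(0,\eta]\cap\Q$ such that
\begin{equation}\label{eq:fibre}
(F_W,\ B^\eta_W|_{F_W}+\gamma G)\ \text{ is lc for every effective }G\sim_\Q L|_{F_W}.
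\end{equation}
By Lemma \ref{lem:big} and \eqref{eq:close}, there is an $\frac\epsilon2$-lc pair $(F,\Theta)$ with $K_F+\Theta\sim_\Q0$, whose crepant boundary on $F_W$ is at least $B^\eta_W|_{F_W}$. Let $G_F$ be the pushforward of $G$. Both $A-\Theta$ and $A-\theta G_F$ are ample. So $(F,\Theta+\gamma G_F)$ is lc for a constant $\gamma$, by Theorem \ref{thm:known}(2). Since $G$ is nef, it is at most the pullback of $G_F$. This gives \eqref{eq:fibre}.

Let $H$ be the sum of $L'$ and a small ample $\Q$-divisor. Let $\Gamma\subset Z'$ be a curve cut out by $k-1$ general members of a very ample multiple of $H$, and put $T=f^{-1}(\Gamma)$. Then $T$ is smooth of dimension $d+1$, and adjunction gives
$$K_T+B^\eta_W|_T+M^\eta_W|_T\sim_\Q f^*(K_\Gamma+B_\Gamma+L'|_\Gamma),$$
where $B_\Gamma$ is the discriminant of the left side.

Suppose that $L|_T-\sigma F_W\sim_\Q G\ge0$ for a rational $\sigma>0$. Consider the generalized sub-pair on $T$ with boundary $B^\eta_W|_T+\gamma G$ and nef part $(M^\eta_W-\gamma L)|_T$. It is lc over the generic point of $\Gamma$ by \eqref{eq:fibre}. Its boundary is effective over that point on the model given by $X_1\times_{Z_1}\Gamma$. Its discriminant is at least $B_\Gamma$, because $G\ge0$. So its moduli part has degree at most $L'\cdot\Gamma-\gamma\sigma$. By \S\ref{ss:cbf} this degree is non-negative, and hence $\sigma\le H\cdot\Gamma/\gamma$.

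By Siu's inequality \cite[Theorem 2.2.15]{La04}, $L|_T-\sigma F_W$ is big as soon as $(d+1)\sigma\,L^d\cdot F_W<L^{d+1}\cdot T$. It follows that
$$L^{d+1}\cdot T\le\frac{d+1}\gamma\,(L^d\cdot F_W)(H\cdot\Gamma).$$
Put $b_i=L^{d+i}\cdot f^*H^{k-i}$. We have shown that $b_1\le\frac{d+1}\gamma b_0$. Here $b_0=(L^d\cdot F_W)H^k$ is positive, and $L^d\cdot F_W\le r/\theta^d$. The sequence $b_i$ is log concave by the Khovanskii--Teissier inequalities \cite[\S1.6]{La04}. Therefore
$$\bL^n=b_k\le b_0\Big(\frac{b_1}{b_0}\Big)^k\le\frac r{\theta^d}\Big(\frac{d+1}\gamma\Big)^kH^k.$$
Letting $H$ tend to $L'$ proves the inequality. In particular $\bL'$ is big.

\smallskip
\emph{Step 7. We construct the system on the base.}
Every prime divisor $E$ on $X$ that is vertical over $Z_1$ lies over some prime divisor $w_E$ over $Z_1$. Only finitely many of the $w_E$ are exceptional over $Z_1$. Choose a klt Calabi--Yau boundary on $X$ whose support contains a divisor $E$ over each of them. By the canonical bundle formula, these $w_E$ have log discrepancy less than $1$ for a klt generalized Calabi--Yau pair on $Z_1$. By \S\ref{ss:ft}, their extraction $Z\to Z_1$ can be taken $\Q$-factorial and of Fano type. The prime divisors on $Z$ are exactly the $w_E$. Define $P'$ on $Z$ by
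$$w(P')=\min\{E(P)/e_E\mid E\subset X\text{ lies over }w\}.$$
Then (1) holds by construction, and (2) follows from \eqref{eq:low}. Assertion (3) is Step 6.

It remains to check that $Z$, $B'=B'_Z$, $\bM'$, $P'$, $\bD'$ and $s$ form a system. If $E\subset X$ lies over $w$, then
\begin{equation}\label{eq:base}
0\le e_E\,a'(w)\le a(E)\le1.
\end{equation}
So $B'\ge0$, and $(Z,B'+\bM')$ is lc. By Step 5, $N'\bM'$ has integral coefficients, hence is b-Cartier.

(S1) Let $w(P')>0$, and let $E$ attain the minimum. Then $E$ is a component of $P$, hence of $B$. So $a'(w)<1$ by \eqref{eq:base}. If $a'(w)>0$, then $a'(w)\ge1/N'$, and \eqref{eq:base} gives $e_E\le N'$ and $E\not\subset\lfloor B\rfloor$. Thus $w(P')\ge1/(cN')$.

(S2) The order of a function at a very general point of $Z$ equals the order of its pullback at a very general point above it.

(S3) The b-divisor $\bL'$ is b-nef and big. If $a'(w)=0$, then $\bD'(w)\ge\delta$ by Step 4. For $w\subset Z$, let $E$ attain the minimum in the definition of $w(P')$. From $D_X\le sP+B$ we get $a_\eta(E)\le1+s\,E(P)$. Hence
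$$\bD'(w)\le\frac{a_\eta(E)}{e_E}-a'(w)\le s\,w(P')+1-a'(w).$$
That is, $D'_Z\le sP'+B'$.

(S4) Given $w$ over $Z$, take $v$ as in \eqref{eq:lift}. If $w$ is an lc place, then so is $v$. For $g\in V'_m\subset V_m$ we have $w(g)=v(g)/e_v$. So (S4) for $v$ gives (S4) for $w$, with the constant $c/\eta$.

Thus any integer $c'\ge\max\{cN',1/\delta,c/\eta\}$ will do.
\end{proof}

\section{Proof of Theorem \ref{thm:system}}\label{sec:induction}

We use induction on $n$. The case $n=0$ is trivial.

\smallskip
\emph{Step 1. The theorem holds if $K_X+2\theta sP$ is not pseudo-effective, with a constant that also depends on $\theta$.}
Apply Proposition \ref{prop:descent}, and then the induction hypothesis on $Z$. Since $V'_m\subset V_m$, we have $\lambda'_j\ge\lambda_j$ for $j\le k$, and so $\Pi'\le\Pi$. This gives (a) and (b). Assertion (c) follows because $\C(Z)$ is algebraically closed in $\C(X)$.

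From now on put $\theta=1/(6c)$, and assume that $K_X+2\theta sP$ is pseudo-effective. Then $P$ is big, since $-K_X$ is. Let $X\dashrightarrow Y$ be a minimal model of $P$. The nef divisor $P_Y$ defines the same spaces $V_m$, and $K_Y+3\theta sP_Y$ is big.

\smallskip
\emph{Step 2. We show that $\bD(v)\le3s\,v(P_Y)$ for every lc place $v$.}
Let $\pi:W\to Y$ be a model to which $\bM$ descends. Then
$$3\theta s\,\pi^*P_Y=\big(\pi^*(K_Y+3\theta sP_Y)+M_W\big)+\pi^*B_Y+(\pi^*M_Y-M_W).$$
The first summand is big, and the other two are effective. So by \eqref{eq:place} there is an effective $G\sim_\Q3\theta sP_Y$ with $v(G)\ge a(v,Y)$. Write $G=3\theta sP_Y+\frac1l\dv g$ with $g\in V_{3\theta sl}$. By (S4),
$$a(v,Y)\le3\theta s\,v(P_Y)+3\theta c\,\bD(v)\le\tfrac12s\,v(P_Y)+\tfrac12\bD(v).$$
Substituting this in \eqref{eq:D} proves the claim. Consequently, every lc place $v$ satisfies $v(P_Y)\ge1/(3cs)$ and
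\begin{equation}\label{eq:rebalanced}
v(g)\le3cm\,v(P_Y)\quad\text{for }0\ne g\in V_m.
\end{equation}

\smallskip
\emph{Step 3. We bound $\lambda_n$.}
Let $\tau\ge1$ be the least number with $\tau\,v(P_Y)\ge1$ for all lc places $v$. The values $v(P_Y)$ are rational with a common denominator. So either $\tau=1$, or $\tau\,S(P_Y)=1$ for some lc place $S$.

On the $\frac1N$-lc model of Lemma \ref{lem:model}(2), the pullback of $\tau P_Y$ has non-zero coefficients at least $1/c$. By Theorem \ref{thm:known}(3), there is a constant $m_0$ such that
\begin{equation}\label{eq:birational}
\C(V_{m_0\tau})=\C(X),\qquad\text{and hence }\lambda_j\le m_0\tau\text{ for all }j.
\end{equation}

\smallskip
\emph{Step 4. We find a constant $C_1$ such that $\vol(\tau P)\le C_1\Pi(\tau)$, and such that \textup{(b)} and \textup{(c)} hold with this constant for $m\le\tau/C_1$.}
Suppose that $\tau=1$. By (S2), we have $\vol(P)\le c^n$, and $V_m=\C$ for $m<1/c$. So the assertion is clear.

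Suppose that $\tau>1$. Let $Y_1\to Y$ extract $S$, or be the identity if $S$ lies on $Y$. Let $P_1$ be the pullback of $P_Y$. By \eqref{eq:rebalanced}, the data
$$(Y_1,B_{Y_1}+\bM),\qquad P_1,\qquad \tau\overline{P_1},\qquad\tau$$
form an $(n,N,3c)$-system, with the same spaces $V_m$.

Put $\theta_1=1/(15c)$. We claim that $K_{Y_1}+2\theta_1\tau P_1$ is not pseudo-effective. Otherwise $3\theta_1\tau P_1-S$ would be big, because $-K_{Y_1}-S$ is pseudo-effective. There would then be $m$ and $0\ne g\in V_m$ with
$$\frac{S(g)}m\ge\frac1{3\theta_1\tau}-\frac1\tau=\frac{5c-1}\tau>\frac{3c}\tau.$$
This contradicts \eqref{eq:rebalanced}. So Step 1 applies to the new system. The assertion follows, because $\vol(\tau P)\le(\bM+\tau\overline{P_1})^n$.

\smallskip
\emph{Step 5. Conclusion.}
By \eqref{eq:birational}, we have $\Pi(\tau)\le m_0^n\prod_j(\tau/\lambda_j)$. So Step 4 gives
$$\lambda_1\cdots\lambda_n\vol(P)\le C_2:=C_1m_0^n.$$
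Hence $\vol(mP)\le C_2\Pi(m)$ for every $m$. Now (a) follows from
$$\bL^n\le\vol(sP-K_X)\le\vol\big((1+2\theta)sP\big)\le2^nC_2\Pi(s).$$

For $m\ge m_0\tau$, the space $V_m$ maps $X$ birationally onto a non-degenerate variety of degree at most $\vol(mP)$. Therefore
$$\dim V_m\le\vol(mP)+n\le(C_2+n)\Pi(m).$$
For $\tau/C_1\le m\le m_0\tau$ we have $V_m\subset V_{m_0\tau}$ and $\Pi(m_0\tau)\le(m_0C_1)^n\Pi(m)$. Together with Step 4, this proves (b). Finally, $\C(V_{m_0C_1m})=\C(X)$ for $m\ge\tau/C_1$. Together with Step 4, this proves (c). \qed

\section{Fano varieties}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
We may assume that $X$ is $\Q$-factorial, that $N\ge2$ and that $c$ is an integer. Put $\bM=-\overline{(K_X+B)}$, which is $\Q$-linearly trivial.

For $0\ne g\in V_m$, the divisor $P+\frac1m\dv g$ is effective. So the hypotheses give (S2), and they give $|v(g)|\le cm\,v(P)$ for every lc place $v$. (For irrational $m$, approximate it from above.) Since $P$ is big, some such $g$ has $v(g)\ne0$. Hence $v(P)>0$ for every lc place. These values have a common denominator. So, for every sufficiently large rational $s$, we obtain an $(n,N,c)$-system by putting $\bD=s\overline P$.

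Apply Theorem \ref{thm:system} and let $s\to\infty$. This yields the two upper bounds and the assertion on fields.

For the lower bounds, choose algebraically independent $g_1,\dots,g_n$ with $g_j\in V_{\lambda_j}$. The monomials $\prod g_j^{i_j}$ with $\sum i_j\lambda_j\le m$ are linearly independent elements of $V_m$. Their number is asymptotic to $m^n/(n!\,\lambda_1\cdots\lambda_n)$, which gives $\lambda_1\cdots\lambda_nP^n\ge1$. For every $m$, their number is at least
$$\prod_j\Big(\Big\lfloor\frac m{n\lambda_j}\Big\rfloor+1\Big)\ge n^{-n}\Pi(m).$$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem 1.7]{Bi19} there are $N=N(n,\mathfrak R)$ and $B\ge\Delta$ such that $(X,B)$ is lc and $N(K_X+B)\sim0$. Put $P=B-\Delta$. Then $V_m\cong H^0(\lfloor mA\rfloor)$ whenever $N$ divides $m$.

We check the hypotheses of Theorem \ref{thm:balanced}. Along a component of $P$ outside $\lfloor B\rfloor$, the coefficient of $\Delta$ is at most $1-1/N$. Only finitely many elements of $\Phi(\mathfrak R)$ have this property. So the coefficient of $P$ there is bounded from below.

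For an effective $G\sim_\Q P$, the pair $(X,\Delta+\alpha G)$ is lc. Hence $G$ has multiplicity at most $n/\alpha$ at every smooth point. Moreover, for every lc place $v$ of $(X,B)$,
$$\alpha\,v(G)\le a(v,X,\Delta)=v(P).$$
So Theorem \ref{thm:balanced} applies, with $c$ depending only on $n,\alpha,\mathfrak R$.

By (S2) we have $\lambda_j\ge1/c$, and therefore
$$\lambda_j\le m_j\le\lambda_j+N\le(1+cN)\lambda_j.$$
All three assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:doubling}]
Apply Theorem \ref{thm:main}(1) with $\Delta=0$ and $\alpha=1/(n+1)$. Doubling $m$ multiplies the product by at most $2^n$.
\end{proof}

\section{Klt singularities}

We deduce Theorem \ref{thm:local} from Theorem \ref{thm:balanced}, applied to a projective cone. We need two facts about the minimizer $v$.

First, $R=\gr_v\mathcal O_{X,x}$ is finitely generated, and $Y=\Spec R$ is a K-semistable Fano cone. Its Reeb vector $\xi$ is given by the grading, and the corresponding valuation minimizes the normalized volume on $Y$. Moreover, $Y$ is the central fibre of the degeneration of $X$ along a Koll\'ar component. See \cite{LX18,XZ25}.

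Second, there is $\gamma=\gamma(n)>0$ with the following property \cite[Lemma 3.4]{Zh24}. If $v_*$ is the minimizer of an $n$-dimensional klt singularity, scaled to have log discrepancy $1$, then every non-zero $g$ in the maximal ideal satisfies
\begin{equation}\label{eq:izumi}
\lct(\dv g)\ge\gamma/v_*(g).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:local}]
\emph{Step 1. We pass to a graded ring.}
Shrink $X$ so that $IK_X\sim0$. On the total space of the degeneration, $I$ times the canonical class is trivial away from the principal prime divisor $Y$, and hence is trivial. By adjunction, $IK_Y\sim0$.

Choose a rational Reeb vector $\xi'$ of log discrepancy $1$, with $\frac12\xi\le\xi'\le2\xi$ on the weights of $R$. Write $\xi'=\deg/a$, where $\deg$ is an integral grading whose degrees generate $\Z$. Passing from $\xi$ to $\xi'$ changes all degrees by a factor of at most $2$. So it suffices to prove the displayed inequalities for $H(t)=\dim R_{\le at}$ and the corresponding $\mu_j$. By \eqref{eq:izumi},
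\begin{equation}\label{eq:cone}
\Big(Y,\frac{\gamma a}{2l}\dv g\Big)\text{ is lc for }0\ne g\in R_l,\ l>0.
\end{equation}
In particular $\mu_1\ge\gamma/2$.

\smallskip
\emph{Step 2. We choose $B$ and $P$.}
Let $\overline Y=\Proj R[u]$, with $\deg u=1$, and let $S=(u=0)$. Then $(\overline Y,S)$ is plt, $-(K_{\overline Y}+S)\sim_\Q aS$ is ample, and $H^0(\overline Y,lS)=R_{\le l}$. Since $IK_Y\sim0$, the number $Ia$ is an integer and $-I(K_{\overline Y}+S)\sim IaS$.

By \cite[Theorem 1.7]{Bi19} there are a multiple $N=N(n,I)$ of $I$ and an lc pair $(\overline Y,B)$, with $B=S+B_0$, $B_0\ge0$ and $N(K_{\overline Y}+B)\sim0$. Put
$$P=B_0+aS.$$
Then $P$ is ample, and $V_m\cong R_{\le2am}$ when $N$ divides $m$. The first hypothesis of Theorem \ref{thm:balanced} holds for every $c\ge N$.

\smallskip
\emph{Step 3. We check that $P$ is balanced.}
Let $G\sim_\Q P$ be effective. Write $G=G_0+bS$ with $S\not\subset\Supp G_0$, so that $0\le b\le2a$. We claim that $(\overline Y,S+\frac\gamma4G_0)$ is lc.

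We may assume that $G_0=\frac1k\dv g$, where $g\in R[u]$ is homogeneous of degree $l$, with $0<l\le2ak$, and is not divisible by $u$. Scaling $u$ preserves $S$, and it specializes $g$ to a non-zero element of $R_l$. Log canonicity is an open condition, so we may assume $g\in R_l$. As $\frac\gamma{4k}\le\frac{\gamma a}{2l}$, the claim holds on $Y$ by \eqref{eq:cone}. Near $S$, the variety $\overline Y$ is the quotient of $(Y\setminus\{\text{vertex}\})\times\mathbb A^1$ by a $\mathbb G_m$-action that has finite stabilizers and is free in codimension one. So the claim holds there too.

It follows that $G$ has multiplicity at most $4n/\gamma$ at every smooth point of $Y$. If $w$ is an lc place of $(\overline Y,B)$, then $a(w,\overline Y,S)=w(B_0)$, and so
$$w(G)\le\frac4\gamma\,w(B_0)+2a\,w(S)\le\max\Big\{\frac4\gamma,2\Big\}\,w(P).$$

\smallskip
\emph{Step 4. Conclusion.}
Theorem \ref{thm:balanced} now applies, with constants depending only on $n$ and $I$. We have $H(2m)=\dim V_m$ for $m\in N\Z_{>0}$, and
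$$\mu_j\le2(\lambda_j+N),\qquad\lambda_j\le\tfrac12\mu_j+N.$$
Both $\mu_j$ and $\lambda_j$ are bounded from below, so their ratio is bounded in both directions. This proves the displayed inequalities for $t\in2N\Z_{>0}$. They extend to all $t\ge0$ because $H$ is increasing and $H(0)=1$.

The doubling inequality is an immediate consequence. The last assertion follows by letting $t\to\infty$, since $\widehat{\vol}(x,X)=\lim n!\,H(t)/t^n$ for the original function $H$.
\end{proof}

\begin{thebibliography}{BHW93}

\bibitem[AI20]{AI20} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).

\bibitem[BHW93]{BHW93} U. Betke, M. Henk and J. M. Wills, \emph{Successive-minima-type inequalities}, Discrete Comput. Geom. \textbf{9} (1993).

\bibitem[Bi19]{Bi19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

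\bibitem[Bi21]{Bi21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[Bi23a]{Bi23a} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[Bi23b]{Bi23b} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BZ16]{BZ16} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[BJ20]{BJ20} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[DS14]{DS14} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. \textbf{213} (2014).

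\bibitem[Fi20]{Fi20} S. Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020).

\bibitem[FM20]{FM20} S. Filipazzi and J. Moraga, \emph{Strong $(\delta,n)$-complements for semi-stable morphisms}, Doc. Math. \textbf{25} (2020).

\bibitem[FO18]{FO18} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem[Ji20]{Ji20} C. Jiang, \emph{Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La04]{La04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LX18]{LX18} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. \textbf{1} (2018).

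\bibitem[OAI26]{OAI26} OpenAI, \emph{Uniform Cartier sections for Fano type contractions}, preprint, 2026, github.com/openai/math.

\bibitem[PS09]{PS09} Yu. G. Prokhorov and V. V. Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[XZ24]{XZ24} C. Xu and Z. Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, preprint, 2024.

\bibitem[XZ25]{XZ25} C. Xu and Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem[Zh24]{Zh24} Z. Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components, II}, Geom. Topol. \textbf{28} (2024).

\end{thebibliography}

\end{document}
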